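\documentclass[12pt,a4paper]{amsart}

\title[Coxeter Arrangements and Root Finding]%
{The Genus of Coxeter Arrangements and the\\ Topological Complexity of Root Finding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[a4paper,margin=1in,includeheadfoot]{geometry}
\usepackage{parskip}
\usepackage{amssymb}

\newcommand{\Size}[1]{\left| #1 \right|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Sal}{\operatorname{Sal}}
\newcommand{\Asc}{\operatorname{Asc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\tc}{\operatorname{tc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\emptyset}{\varnothing}

\numberwithin{equation}{section}
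\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\begin{abstract}
  Smale asked how many branchings an algorithm needs in order to
  approximate all roots of a complex polynomial of degree $n$.  Vassiliev
  found the answer for prime powers.  We show that for every $n$ it is
  $n - \min_p D_p(n)$, where $D_p(n)$ is the sum of the digits of $n$ in the
  prime base $p$.  The Schwarz genus of the covering of the space of
  square-free polynomials by their ordered roots is larger by one.  Both
  statements are cases of a formula for finite Coxeter groups, which we
  prove by induction from parabolic subgroups.
\end{abstract}

\maketitle

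\section{Introduction}
\label{sec:intro}

Let $(W,S)$ be a finite Coxeter system of rank $r \geq 1$, with real
reflection representation $V$ and complexification $V_\C$.  A set of basic
invariants defines a map $\pi \colon V_\C \to B = \C^r$, which identifies $B$
with $V_\C/W$.  Over the complement of the discriminant, $\pi$ restricts to a
covering $M \to M/W$, where $M$ is the complement of the reflection
arrangement.  The \emph{genus} $g(W)$ of this covering, in the sense of
Schwarz~\cite{Schwarz}, is the least number of open sets that cover $M/W$
and over each of which there is a continuous section.

The character of $W$ on the cohomology of $M$ was studied by Lehrer and
Solomon~\cite{LS}.  Douglass, Pfeiffer and R\"ohrle~\cite{DPR} approach it
inductively, through the top components attached to the parabolic subgroups
of $W$.  The genus depends on torsion, which characters do not see.  We show
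that it, too, is governed by parabolic subgroups.

Interest in the genus comes from a problem of Smale~\cite{Smale}.  An
\emph{algorithm} is a finite rooted tree that takes real numbers as input.
A computation node evaluates a real rational function of the numbers
obtained so far, and never divides by zero on an admissible input.  A branch
node chooses one of two edges by comparing such a number with $0$.  A leaf
outputs some of the numbers obtained.  The \emph{topological complexity} of
a problem is the least number of branch nodes in an algorithm that solves
it.  Our main result determines this number for the problem that Smale
considered.

\begin{Main}\label{thm:a}
  Let $n \geq 2$, and for a prime $p$ let $D_p(n)$ be the sum of the digits
  of $n$ in base $p$.  Consider the problem of finding, to within $\delta$,
  all roots of $x^n + a_1x^{n-1} + \dots + a_n$, where $a_i \in \C$ and
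  $\Size{a_i} \leq 1$.  For all sufficiently small $\delta > 0$, its
  topological complexity is
  \begin{align*}
    n - \min_p D_p(n).
  \end{align*}
  Moreover, the symmetric group has genus $g(\Sym_n) = n + 1 - \min_p D_p(n)$.
\end{Main}

Smale~\cite{Smale} proved the lower bound $(\log_2 n)^{2/3}$ for the
complexity.  Vassiliev~\cite{Vas88,Vas92} showed that it lies between
$n - \min_p D_p(n)$ and $n-1$, and that the genus obeys the same bounds
increased by one.  This settles both questions when $n$ is a prime power.
De Concini and Salvetti~\cite{DS} proved that $g(W) = r+1$ for all
irreducible $W$ not of type $A$.  De Concini, Procesi and
Salvetti~\cite{DPS} then found that $g(\Sym_6) = 5$.  They located the
obstruction to $g(\Sym_n) < n$ in the homology of $\Sym_n$ with coefficients
in the integral top component of the Orlik-Solomon algebra.  By studying
this homology, Arone~\cite{Arone} showed that $g(\Sym_n) < n$ if $n$ is
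neither a prime power nor twice a prime power.  To our knowledge, no upper
bound below $n-1$ was known for the genus or for the complexity, for any $n$.

Theorem~\ref{thm:a} is the type $A$ case of a general statement.  For
$L \subseteq S$, let $W_L$ be the subgroup generated by $L$.  Put
\begin{align*}
  r_p(W) &= \min \{\Size{L} : L \subseteq S,\ p \nmid \Size{W : W_L}\}, &
  k(W) &= \max_{p \text{ prime}} r_p(W).
\end{align*}
Thus $r_p(W)$ is the least rank of a parabolic subgroup that contains a
Sylow $p$-subgroup.  For a compact set $K \subseteq B$, let $\tc_\delta(K)$
be the topological complexity of the following problem: given $b \in K$,
find $z \in V_\C$ with $\dist(z, \pi^{-1}(b)) < \delta$.

\begin{Main}\label{thm:b}
  Suppose that $W$ is not a product of two or more groups of type $I_2(m)$
  with $m$ odd.  Let $K$ be a compact neighbourhood of $0$ in $B$.  Then
  \begin{enumerate}
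  \item $g(W) = k(W) + 1$;
  \item $\tc_\delta(K) \leq k(W)$ for all $\delta > 0$, with equality if
    $\delta$ is sufficiently small.
  \end{enumerate}
\end{Main}

For the excluded products we determine both numbers only up to an error of
one.

The lower bounds follow Vassiliev and De Concini--Salvetti; what is new is
the upper bound.  Killing an obstruction by transfer from subgroups of
coprime indices is an idea that we take from \"Ozaydin~\cite{Oz}, and a
related coprimality argument for configuration spaces is due to
Blagojevi\'c and Ziegler~\cite{BZ}.  For stable obstructions to sections of
fibrations, see Klein and Williams~\cite{KW}.  These methods do not apply
directly to Smale's problem, because $\pi$ is ramified and $B$ has real
dimension $2r$, which is outside the stable range.  Both difficulties are
overcome by a vanishing theorem, Proposition~\ref{pro:vanish}, which rests
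on the combinatorics of minimal length double coset representatives.

We prove the vanishing theorem in Section~\ref{sec:parabolic}.  In
Section~\ref{sec:sections} we translate algorithms into sections and obtain
the lower bounds.  Section~\ref{sec:strategy} contains the induction from
parabolic subgroups, and Section~\ref{sec:proofs} assembles the proofs of
the two theorems.

\section{Parabolic Subgroups and the Two-Sided Coxeter Complex}
\label{sec:parabolic}

We write $\ell$ for the length function and $\epsilon$ for the sign
character of $W$.  For $J \subseteq S$, let $W^J$ be the set of shortest
representatives of the cosets $wW_J$, and let $V_J$ be the orthogonal
complement of $\Fix(W_J)$ in $V$.  We use~\cite[Ch.~2]{GP} for the basic
properties of coset representatives.

\begin{Lemma}\label{la:k}\leavevmode
  \begin{enumerate}
  \item The indices $\Size{W:W_L}$ with $\Size{L} \leq k(W)$ have greatest
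    common divisor $1$.
  \item $r_p(\Sym_n) = n - D_p(n)$.
  \item $2k(W) \geq r$, and $2k(W) > r$ under the hypothesis of
    Theorem~\ref{thm:b}.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  Part (i) is immediate from the definition.  A Young subgroup with $m$
  blocks has rank $n-m$.  By Kummer's theorem, its index is prime to $p$ if
  and only if no carry occurs when the block sizes are added in base $p$.
  The largest possible $m$ is therefore $D_p(n)$, which proves (ii).

  For (iii), note that $r_2$ is additive over direct products, and that
  $r_2(W) \geq \codim \Fix(x)$ for every $2$-element $x$.  Suppose that $W$
  is irreducible, with longest element $w_0$.  Then $\codim \Fix(w_0)$ is
  the number of orbits of $s \mapsto s^{w_0}$ on $S$.  This is at least
  $r/2$, with equality only in types $A_{2m}$ and $I_2(m)$, $m$ odd.  In
  type $A_{2m}$ with $m \geq 2$, a product of a $4$-cycle and $m-2$
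  transpositions, all disjoint, has a fixed space of codimension $m+1$.
  Hence $2r_2(W) \geq r$ for every $W$, and the inequality is strict unless
  all components are of type $I_2(m)$ with $m$ odd.  Finally,
  $k(I_2(m)) = 2$ for odd $m \geq 3$.
\end{proof}

Let $C$ be the closed fundamental chamber, and put $C_J = C \cap \Fix(W_J)$.
Choose a point $v_0$ in the interior of $C$, let $P_J$ be the convex hull of
$W_Jv_0$, and put $P = P_S$.  The faces of the polytope $P$ are the $uP_J$,
one for each coset $uW_J$, and the normal cone of $uP_J$ is $uC_J$.
Accordingly, the faces of $\Pi = P + iP \subseteq V_\C$ are indexed by the
pairs of cosets $c = (uW_I, vW_J)$.  The face of $c$ and its normal cone are
\begin{align*}
  \Pi_c &= uP_I + ivP_J, & N_c &= uC_I + ivC_J.
\end{align*}
They have dimensions $\Size{I} + \Size{J}$ and $2r - \Size{I} - \Size{J}$.
We call $(I,J)$ the \emph{type} of $c$.  The stabilizer $W_c$ of $c$ is a
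parabolic subgroup, and it fixes $N_c$ pointwise.  As $C$ is a strict
fundamental domain, $\pi$ embeds each $N_c$ as a closed subset of $B$.

Let $\PP$ be the set of $W$-orbits of such pairs.  The orbits of type
$(I,J)$ correspond to the double cosets $W_I u^{-1}v W_J$.  If
$I \subseteq I'$ and $J \subseteq J'$, then
$(uW_I,vW_J) \mapsto (uW_{I'},vW_{J'})$ maps an orbit $\sigma$ equivariantly
onto an orbit $\tau$, and we write $\sigma \leq \tau$.  Up to reversing the
order, $\PP$ is the face poset of Petersen's two-sided Coxeter
complex~\cite{Petersen}; see also~\cite{KS}.  Each $\sigma \in \PP$ is a
finite set, and the maps $\sigma \to \tau$ make $\sigma \mapsto \sigma$ a
functor from $\PP$ to the category $\FF$ of nonempty finite sets.  In this
way we regard every functor on $\FF$ as a functor on $\PP$.

Put $D = \Pi/W$, and let $D_\sigma$ be the image in $D$ of $\Pi_c$, for
$c \in \sigma$.

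\begin{Lemma}\label{la:cells}
  $D$ is a regular CW complex with closed cells $D_\sigma$ and face poset
  $\PP$.  In particular, $D$ is a ball of dimension $2r$.
\end{Lemma}

\begin{proof}
  Distinct faces of the same type are disjoint, so $D_\sigma = \Pi_c/W_c$.
  Take the barycentre of $\Pi_c$ as the origin of its affine span.  As a
  $W_c$-module, this span is the sum of the complexified reflection
  representation of $W_c$ and a trivial module.  Basic invariants of $W_c$,
  together with linear coordinates on the trivial summand, identify its
  quotient with a Euclidean space on which dilations act with positive
  weights.  Hence $\partial\Pi_c/W_c$ is a sphere and $D_\sigma$ is the cone
  over it.  This sphere is the union of the $D_\rho$ with $\rho < \sigma$.
\end{proof}

Orient the cones $N_c$ in a $W$-invariant way, those of dimension $2r$ by the
complex structure.  Orient $\Pi_c$ so that $\Pi_c \times N_c$ has the complex
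orientation.  The group $W_c$ preserves the orientation of $\Pi_c$ and acts
freely outside a subset of codimension $2$.  So the orientations descend to
$D$, and the incidence numbers $[\tau:\sigma] = \pm 1$ of $D$ are those of
$\Pi$.  Up to a sign that depends only on the dimension, they are also the
incidence numbers of the normal fan.

For a functor $A$ from $\PP$ to abelian groups, let $H^j(A)$ be the
cohomology of the complex
\begin{align*}
  C^j(A) &= \bigoplus_{\dim \sigma = j} A(\sigma), &
  (da)(\tau) &= \sum_{\sigma} [\tau:\sigma]\, A(\sigma \to \tau)\, a(\sigma),
\end{align*}
where the second sum is over the facets $\sigma$ of $\tau$.  Given a functor
$T$ from $\FF$ to abelian groups and $L \subseteq S$, define a functor $T_L$
on $\PP$ by
\begin{align*}
  T_L(\sigma) = \bigoplus_{O \in W_L \backslash \sigma} T(O).
\end{align*}
Thus $T_S = T$, and the inclusions $O \subseteq \sigma$ induce a map
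$T_L \to T_S$.

\begin{Proposition}\label{pro:vanish}
  Let $L \subseteq S$.
  \begin{enumerate}
  \item For every functor $T$ on $\FF$, we have $H^j(T_L) = 0$ for
    $j > \Size{L}$.
  \item If $T$ is constant with value $G$, then $H^j(T_L) = 0$ for $j > 0$
    and $H^0(T_L) = G$.  The map $H^0(T_L) \to H^0(T_S)$ is multiplication
    by $\Size{W:W_L}$.
  \end{enumerate}
\end{Proposition}

\begin{proof}
  (ii) The images of the cones $N_c$ decompose $V_\C/W_L$ into cells, and
  $C^j(T_L)$ is the group of cellular Borel--Moore chains of dimension
  $2r-j$ with coefficients in $G$.  Since $V_\C/W_L \cong \C^r$, the only
  homology comes from the fundamental class.  It is the sum of all cells of
  dimension $2r$, and $\Size{W:W_L}$ of these lie over each such cell of~$B$.

  (i) The complex $C^\bullet(T_L)$ is bounded, is exact in $T$, and commutes
  with direct sums.  By Yoneda's lemma there is an exact sequence
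  $0 \to T'' \to T' \to T \to 0$ in which $T'$ is a direct sum of functors
  $O \mapsto \Z[O^m]$ with $m \geq 1$.  If (i) holds for these functors, then
  $H^j(T_L)$ embeds in $H^{j+1}(T''_L)$ for $j > \Size{L}$, and (i) follows
  for all functors by descending induction on $j$.  So let
  $T(O) = \Z[O^m]$.

  Consider the space
  \begin{align*}
    Y = \{(z_1, \dots, z_m) \in V_\C^m : W_Lz_1 = \dots = W_Lz_m\}.
  \end{align*}
  It is decomposed into cones, one for each tuple $(c_1, \dots, c_m)$ of
  pairs in a common $W_L$-orbit, and such a cone projects isomorphically
  onto $N_{c_1}$.  Hence $H^j(T_L)$ is the Borel--Moore homology of $Y$ in
  degree $2r-j$.  Now $Y$ is the product of $\R^{2r-2\Size{L}}$ with the
  corresponding space for the Coxeter system $(W_L,L)$.  So we may assume
  that $L = S$.

  The complex $C^\bullet(T)$ has a basis consisting of the tuples
  $(u_iW_I, v_iW_J)_{1 \leq i \leq m}$ whose entries lie in a common
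  $W$-orbit.  Filter it by $\Size{I}$.  In the associated graded complex the
  differential only enlarges $J$.  This complex is therefore a direct sum,
  indexed by $I$ and the cosets $u_iW_I$.  Fix a summand, fix the
  representatives $u_i$, and let $x_i$ be the shortest element of
  $u_i^{-1}v_iW_J$.  The entries lie in a common orbit if and only if
  $W_Ix_iW_J$ does not depend on $i$.

  Write $x_i = y_iw_i$, where $y_i \in W_I$ and $w_i$ is shortest in
  $W_Ix_i$.  The lengths add and $x_i \in W^J$, so $w_i \in W^J$.  Hence
  $w_i$ is the shortest element of $W_Ix_iW_J$.  The condition on the
  entries thus says that $W_Ix_1 = \dots = W_Ix_m$, which does not involve
  $J$.  So the summand has a basis of pairs $(x,J)$, where
  $x = (x_1, \dots, x_m)$ is a tuple in a common coset $W_Iw$ and
  \begin{align*}
    J \subseteq \Asc(x) = \{s \in S : \ell(x_is) > \ell(x_i) \text{ for all } i\}.
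  \end{align*}
  The differential of $(x,J)$ has one term $\pm(x', J \cup \{s\})$ for each
  $s \notin J$.  Here $x' = x$ if $s \in \Asc(x)$, and otherwise
  $\sum \ell(x_i') < \sum \ell(x_i)$.  Filter once more, by
  $\sum \ell(x_i)$.  The associated graded complex has one summand for each
  $x$, with basis the subsets of $\Asc(x)$.  If $\Asc(x)$ contains an
  element $s$, this summand is the mapping cone of the isomorphism
  $J \mapsto \pm(J \cup \{s\})$, so it is acyclic.  If $\Asc(x)$ is empty,
  it is concentrated in degree $\Size{I} \leq r$.  Hence $H^j(T) = 0$ for
  $j > r$.
\end{proof}

\section{The Reflection Arrangement and Approximate Sections}
\label{sec:sections}

A \emph{$\delta$-section} over $U \subseteq B$ is a continuous map
$\phi \colon U \to V_\C$ such that $\dist(\phi(b), \pi^{-1}(b)) < \delta$ for
all $b \in U$.  The distance in question is the distance from $\pi(\phi(b))$
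to $b$ in the quotient metric, so it is continuous in $b$.  For
$K \subseteq B$, let $g_\delta(K)$ be the least number of relatively open
sets that cover $K$ and admit $\delta$-sections.  For a $W$-stable subset
$Z \subseteq M$, let $g(Z)$ be the genus of the covering $Z \to Z/W$.  The
next lemma records arguments of Smale~\cite{Smale} and
Vassiliev~\cite{Vas92}.

\begin{Lemma}\label{la:algorithm}\leavevmode
  \begin{enumerate}
  \item If $K \subseteq B$ is compact, then $\tc_\delta(K) = g_\delta(K) - 1$.
  \item If $Z \subseteq M$ is compact and $W$-stable, then
    $g(Z) \leq g_\delta(\pi(Z))$ for small $\delta$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  (i) An algorithm with $t$ branch nodes has $t+1$ leaves.  The output of a
  leaf is defined, continuous and accurate to within $\delta$ on an open set
  that contains all inputs reaching that leaf.  So $g_\delta(K) \leq t+1$.

  Conversely, let $\phi_0, \dots, \phi_t$ be $\delta$-sections over an open
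  cover of $K$, and let $\theta_0, \dots, \theta_t$ be a subordinate
  partition of unity.  Put $\eta = 1/(4t+4)$.  By the Weierstrass theorem
  there are real polynomials $h_i$ with
  $\Size{h_i - (\theta_i - 3\eta)} < \eta$ on $K$.  At each point of $K$ some
  $\theta_i$ is at least $4\eta$, and then $h_i \geq 0$.  Also, $h_i \geq 0$
  implies $\theta_i \geq 2\eta$.  On the compact set
  $\{\theta_i \geq 2\eta\}$, approximate $\phi_i$ by a real polynomial map
  that is still a $\delta$-section.  The algorithm tests
  $h_0, \dots, h_{t-1}$ in turn and evaluates the map belonging to the first
  nonnegative one.  If all are negative, it evaluates the last map.

  (ii) Choose $\delta$ so that distinct points of an orbit in $Z$ are more
  than $2\delta$ apart.  Passing to the nearest point of the fibre then turns
  a $\delta$-section into a continuous section.
\end{proof}

We need the following results of Salvetti~\cite{Sal87,Sal94}.  The space $M$
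deformation retracts equivariantly onto a finite free $W$-complex $\Sal(W)$,
with cells $we_J$ for $w \in W$ and $J \subseteq S$.  The real part $\Re$
maps the closure of $e_J$ homeomorphically onto $P_J$, and
\begin{align}\label{eq:boundary}
  \partial e_S = \sum_{\Size{J} = r-1} \pm \sum_{w \in W^J} \epsilon(w)\, w e_J.
\end{align}
Apart from the twist by $\epsilon$, the coefficients here are basis elements
of Solomon's descent algebra~\cite{Solomon}.

For $k \geq 0$ and $O \in \FF$, let $E_k(O)$ be the join of $k+1$ copies of
$O$.  Its points are formal sums $t_0c_0 + \dots + t_kc_k$, with $t_i \geq 0$
and $\sum t_i = 1$, where the \emph{label} $c_i \in O$ is defined if
$t_i > 0$.  It is a $(k-1)$-connected complex of dimension $k$, functorial in
$O$.  The following lower bound is proved by the method
of~\cite{Vas88,DS}.

\begin{Proposition}\label{pro:lower}
  There is a compact $W$-stable set $Z \subseteq M$ with $g(Z) > k(W)$.
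\end{Proposition}

\begin{proof}
  Put $k = k(W)$.  Choose $p$ and $L$ with $r_p(W) = \Size{L} = k$ and
  $p \nmid \Size{W:W_L}$.  Then $p$ divides $\Size{W_L:W_J}$ for all
  $J \subsetneq L$.  If $z_0 \in V$ has stabilizer $W_L$ and $t > 0$ is
  small, then $z_0 + t\Sal(W_L) \subseteq M$.  Let $Z$ be the union of the
  $W$-translates of this set.

  Suppose that $g(Z) \leq k$.  A partition of unity then gives a $W$-map
  $Z \to E_{k-1}(W)$.  The target is a free $W_L$-complex of dimension $k-1$,
  so it maps equivariantly to the $(k-2)$-connected space
  $V_L \setminus \{0\}$.  We obtain a $W_L$-map
  $f \colon \Sal(W_L) \to V_L \setminus \{0\}$.  For $k = 1$ this is absurd,
  since $\Sal(W_L)$ is connected.

  Let $k \geq 2$.  On the $(k-1)$-skeleton, $\Re$ is a second $W_L$-map to
  $V_L \setminus \{0\}$.  After an equivariant homotopy, $f$ agrees with
  $\Re$ on the $(k-2)$-skeleton.  The difference cochain $\Delta$ of the two
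  maps takes values in $\pi_{k-1}(V_L \setminus \{0\}) = \Z$, and it
  satisfies $\Delta(we) = \epsilon(w)\Delta(e)$.  On $\partial e_L$, the map
  $\Re$ has degree $\pm 1$ and $f$ has degree $0$.  By~\eqref{eq:boundary},
  \begin{align*}
    \pm 1 = \Delta(\partial e_L)
    = \sum_{J \subseteq L,\ \Size{J} = k-1} \pm \Size{W_L:W_J}\, \Delta(e_J)
    \equiv 0 \pmod p,
  \end{align*}
  a contradiction.
\end{proof}

For the upper bound we use sections over $D$.  Let $T$ be a functor from
$\PP$ to spaces.  A \emph{section} of $T$ is a family of continuous maps
$s_\sigma \colon D_\sigma \to T(\sigma)$ such that
\begin{align*}
  s_\tau|_{D_\sigma} = T(\sigma \to \tau) \circ s_\sigma
  \quad\text{whenever } \sigma \leq \tau.
\end{align*}
We denote the space of sections by $\Gamma(T)$.  It is a model for the
homotopy limit of $T$.

\begin{Proposition}\label{pro:cover}
  If $\Gamma(E_k) \neq \emptyset$, then $g_\delta(B) \leq k+1$ for all
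  $\delta > 0$.
\end{Proposition}

\begin{proof}
  Rescale $v_0$ so that $\Pi$ lies in the open ball of radius $\delta$.  For
  $z \in V_\C$, let $q(z)$ be the point of $\Pi$ nearest to $z$.  The maps
  $q$ and $z \mapsto z - q(z)$ are continuous and equivariant.  They induce
  maps $\bar{q} \colon B \to D$ and $\kappa \colon B \to B$, and every point
  of $\pi^{-1}(\kappa(b))$ is at distance less than $\delta$ from
  $\pi^{-1}(b)$.  The closed sets $B_\sigma = \pi(\Pi_c + N_c)$, where
  $c \in \sigma$, cover $B$.  For $b \in B_\sigma$ we have
  $\bar{q}(b) \in D_\sigma$, and $\kappa(b) \in \pi(N_c)$ for every
  $c \in \sigma$.

  Let $s \in \Gamma(E_k)$.  The maps $E_k(\sigma \to \tau)$ preserve the
  coordinates $t_i$, so $s$ defines continuous functions $t_0, \dots, t_k$ on
  $D$.  The open sets $U_i = \{b : t_i(\bar{q}(b)) > 0\}$ cover $B$.  For
  $b \in U_i \cap B_\sigma$, let $c_i \in \sigma$ be the $i$th label of
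  $s_\sigma(\bar{q}(b))$, and let $\phi_i(b)$ be the unique point of
  $N_{c_i}$ over $\kappa(b)$.  The label is locally constant, so $\phi_i$ is
  continuous on $U_i \cap B_\sigma$.

  It remains to see that $\phi_i(b)$ does not depend on $\sigma$.  Let
  $D_\rho$ be the cell that contains $\bar{q}(b)$ in its interior.  Then
  $b \in B_\rho$ and $\rho \leq \sigma$.  The label $c_i' \in \rho$ defined by
  $s_\rho$ maps to $c_i$, so $N_{c_i} \subseteq N_{c_i'}$.  Since $N_{c_i'}$
  has only one point over $\kappa(b)$, the cells $\rho$ and $\sigma$ give the
  same value.  Hence $\phi_i$ is a $\delta$-section over $U_i$.
\end{proof}

\section{The Inductive Strategy}
\label{sec:strategy}

The idea is easiest to see for the covering $M \to M/W$.  Let $r \geq 3$.
The only obstruction to $g(W) \leq r$ is a class in $H^r(M/W)$, with local
coefficients.  For $L \neq S$, the covering $M \to M/W_L$ is pulled back from
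the covering attached to $W_L$, whose genus is at most $\Size{L}+1 \leq r$.
So the obstruction vanishes on $M/W_L$, and by transfer it is annihilated by
$\Size{W:W_L}$.  This already shows that $g(\Sym_n) < n$ whenever $n$ is not
a prime power.

To deal with the higher obstructions and with ramification, we proceed in two
steps.  First we induce stable sections of $E_k$ from parabolic subgroups.
Then we turn a stable section of degree $1$ into an actual section.

If $A$ is a functor from $\PP$ to spectra, we replace it by a functor to
$\Omega$-spectra and apply $\Gamma$ at each level.  The resulting spectrum
$\Gamma(A)$ depends on $A$ in a way that preserves fibre sequences and
commutes with $\Omega^\infty$.  The skeleta of $D$ give a natural spectral
sequence with finitely many columns (cf.~\cite[Ch.~XI]{BK}),
\begin{align}\label{eq:ss}
  H^j(\pi_i A) \Longrightarrow \pi_{i-j}\Gamma(A).
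\end{align}
Let $\Sph$ be the sphere spectrum, and write $\Sph[Y] = \Sigma^\infty Y_+$
for a space $Y$.  As $D$ is contractible, $\pi_0\Gamma(\Sph) = \Z$.  Thus the
map from $E_k$ to a point induces a homomorphism
\begin{align*}
  \deg \colon \pi_0\Gamma(\Sph[E_k]) \to \Z.
\end{align*}

\begin{Proposition}\label{pro:induce}
  If $L \subseteq S$ and $\Size{L} \leq k$, then $\Size{W:W_L}$ lies in the
  image of $\deg$.
\end{Proposition}

\begin{proof}
  Define functors from $\PP$ to spectra by
  \begin{align*}
    A(\sigma) &= \bigvee_{O \in W_L \backslash \sigma} \Sph[E_k(O)], &
    A'(\sigma) &= \bigvee_{O \in W_L \backslash \sigma} \Sph.
  \end{align*}
  The inclusions $O \subseteq \sigma$ and the maps to a point give a
  commutative square
  \begin{align*}
    \begin{array}{ccc}
      A & \longrightarrow & \Sph[E_k] \\
      \downarrow & & \downarrow \\
      A' & \longrightarrow & \Sph.
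    \end{array}
  \end{align*}
  By Proposition~\ref{pro:vanish}\,(ii), the spectral
  sequence~\eqref{eq:ss} for $A'$ is concentrated in the column $j = 0$.
  Hence $\pi_0\Gamma(A') = \Z$, and the map to $\pi_0\Gamma(\Sph)$ is
  multiplication by $\Size{W:W_L}$.  It therefore suffices to show that
  $\pi_0\Gamma(A) \to \pi_0\Gamma(A')$ is surjective.

  Let $F$ be the homotopy fibre of $A \to A'$.  For $O \in \FF$, let $T^i(O)$
  be the $i$th homotopy group of the homotopy fibre of
  $\Sph[E_k(O)] \to \Sph$.  Then $T^i$ is a functor on $\FF$, and
  $\pi_iF = (T^i)_L$.  Since $E_k(O)$ is $(k-1)$-connected, $T^i = 0$ for
  $i < k$.  For $i \geq k$ we have $i + 1 > \Size{L}$, so
  $H^{i+1}((T^i)_L) = 0$ by Proposition~\ref{pro:vanish}\,(i).  Now
  \eqref{eq:ss} gives $\pi_{-1}\Gamma(F) = 0$, and surjectivity follows.
\end{proof}

The second step relies on the fact that $D$, although of dimension $2r$,
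behaves like a complex of dimension $r$ for functors defined on $\FF$.  The
proof is classical obstruction theory, in the form used for
diagrams~\cite{DK}.

\begin{Lemma}\label{la:lift}
  Let $r \geq 2$, and let $T \to T'$ be a natural transformation of functors
  from $\FF$ to simply connected spaces.  Suppose that $T(O) \to T'(O)$ is
  $r$-connected for all $O$.  If $\Gamma(T') \neq \emptyset$, then
  $\Gamma(T) \neq \emptyset$.
\end{Lemma}

\begin{proof}
  Passing to mapping cylinders, we may assume that $T(O) \subseteq T'(O)$.
  As $T(O)$ is simply connected, the groups $R^j(O) = \pi_j(T'(O),T(O))$ do
  not depend on a base point.  They vanish for $j \leq r$, and for $j > r$
  they form a functor from $\FF$ to abelian groups.

  We deform a section $s$ of $T'$ into $T$, one skeleton at a time.  A
  homotopy of $s$ over a skeleton always extends over $D$, by the homotopy
  extension property of the pairs $(D_\tau, \partial D_\tau)$.  Suppose that
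  $s_\sigma$ takes values in $T(\sigma)$ whenever $\dim \sigma < j$.  For a
  $j$-cell $\tau$, the map $s_\tau$ then defines an element
  $o(\tau) \in R^j(\tau)$.  If $o = 0$, which is automatic for $j \leq r$,
  then $s$ can be deformed into $T$ over the $j$-skeleton.

  Let $j > r$.  The homotopy addition theorem, applied to $s_\rho$ for each
  $(j+1)$-cell $\rho$, shows that $o \in C^j(R^j)$ is a cocycle.  By
  Proposition~\ref{pro:vanish}\,(i), we have $o = da$ for some
  $a \in C^{j-1}(R^j)$.  For each $(j-1)$-cell $\sigma$, deform $s_\sigma$
  relative to $\partial D_\sigma$ by a homotopy in $T'(\sigma)$ that ends in
  $T(\sigma)$ and represents $a(\sigma)$.  With the appropriate choice of
  sign, this replaces $o$ by $o - da = 0$.
\end{proof}

\begin{Theorem}\label{thm:upper}
  If $k \geq k(W)$ and $2k > r$, then $\Gamma(E_k) \neq \emptyset$.
\end{Theorem}

\begin{proof}
  If $r = 1$, then $D$ has a single $2$-cell $\tau$, and $\tau$ is a set with
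  one element.  A section exists over the $1$-skeleton because the spaces
  $E_k(O)$ are connected.  It extends over $D$ because $E_k(\tau)$ is a
  simplex.

  Let $r \geq 2$, so that $k \geq 2$.  Write $Q = \Omega^\infty\Sigma^\infty$,
  and let $E'(O)$ be the homotopy fibre of $Q(E_k(O)_+) \to QS^0$ over the
  unit $1 \in QS^0$.  Then $\Gamma(E')$ is the homotopy fibre of
  $\Omega^\infty\Gamma(\Sph[E_k]) \to \Omega^\infty\Gamma(\Sph)$ over the
  constant section $1$.  By Proposition~\ref{pro:induce} and
  Lemma~\ref{la:k}\,(i), the homomorphism $\deg$ is surjective.  Hence
  $\Gamma(E') \neq \emptyset$.

  The natural map $E_k(O) \to Q(E_k(O)_+)$ lies over $1$, so it defines a
  natural transformation $E_k \to E'$.  A choice of base point in $E_k(O)$
  identifies $E_k(O) \to E'(O)$, up to homotopy, with the stabilization map
  $E_k(O) \to QE_k(O)$.  Both spaces are simply connected, and by
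  Freudenthal's theorem the map is $(2k-1)$-connected.  Since
  $2k - 1 \geq r$, Lemma~\ref{la:lift} applies.
\end{proof}

\section{Theorems \ref{thm:a} and \ref{thm:b}}
\label{sec:proofs}

We first treat the general case, and then specialize to symmetric groups.

\begin{proof}[Proof of Theorem~\ref{thm:b}]
  Put $k = k(W)$.  By Lemma~\ref{la:k}\,(iii), Theorem~\ref{thm:upper} and
  Proposition~\ref{pro:cover}, we have $g_\delta(B) \leq k+1$ for all
  $\delta > 0$.  Lemma~\ref{la:algorithm} now gives $\tc_\delta(K) \leq k$
  and $g(\Sal(W)) \leq k+1$.  As $M$ retracts equivariantly onto $\Sal(W)$,
  it follows that $g(W) \leq k+1$.

  Let $Z$ be as in Proposition~\ref{pro:lower}.  Then
  $g(W) \geq g(Z) \geq k+1$.  A dilation does not change $g(Z)$, so we may
  assume that $\pi(Z) \subseteq K$.  For small $\delta$,
  Lemma~\ref{la:algorithm} then yields $\tc_\delta(K) \geq g(Z) - 1 \geq k$.
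\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:a}]
  Let $W = \Sym_n$.  Then $V_\C$ is the hyperplane $\sum z_i = 0$ in $\C^n$,
  and $B$ is the space of monic polynomials of degree $n$ with $a_1 = 0$.  By
  Lemma~\ref{la:k}\,(ii), we have $k(W) = n - \min_p D_p(n)$.  The statement
  on the genus is thus Theorem~\ref{thm:b}\,(i).

  The substitution $x \mapsto x - a_1/n$ requires no branching and takes the
  admissible inputs into a compact neighbourhood of $0$ in $B$.  So $k(W)$
  branch nodes suffice, by Theorem~\ref{thm:b}\,(ii).  Conversely, restrict
  an algorithm to the inputs with $a_1 = 0$, which form a compact
  neighbourhood $K$ of $0$ in $B$, and project its output orthogonally onto
  $V_\C$.  The result has Euclidean error less than $n\delta$.  Hence the
  algorithm has at least $\tc_{n\delta}(K)$ branch nodes, and this number is
  $k(W)$ for small $\delta$.
\end{proof}

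Table~\ref{tab:values} shows the values for the first degrees that are not
prime powers.  The degree $n = 15$ is the first in which the genus is less
than $n-1$.

\begin{table}[htbp]
  \centering
  $\begin{array}{c|cccccccccccccc}
    \hline
    n & 6 & 10 & 12 & 14 & 15 & 18 & 20 & 21 & 22 & 24 & 26 & 28 & 30 & 33 \\
    \hline\hline
    \text{complexity} & 4 & 8 & 10 & 12 & 12 & 16 & 18 & 18 & 20 & 22 & 24 & 26 & 28 & 31 \\
    \text{genus} & 5 & 9 & 11 & 13 & 13 & 17 & 19 & 19 & 21 & 23 & 25 & 27 & 29 & 32 \\
    \hline
  \end{array}$
  \medskip
  \caption{The topological complexity of root finding and the genus of $\Sym_n$.}
  \label{tab:values}
\end{table}

\begin{Remark}
  Each $r_p$ is additive over direct products, but $k(W)$ is not.  In type
  $A_1 \times A_2$, for instance, $r_2 = r_3 = 2$.  So a quadratic and a
  cubic equation can be solved together with two branchings, which is what
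  the cubic needs on its own.
\end{Remark}

\begin{Remark}
  The hypothesis of Theorem~\ref{thm:b} was used only to ensure that
  $2k(W) > r$.  If this inequality fails, then $2k(W) = r$ by
  Lemma~\ref{la:k}\,(iii), and Theorem~\ref{thm:upper} applies with
  $k = k(W)+1$.  In that case $g(W) - 1$ and, for small $\delta$, also
  $\tc_\delta(K)$ lie in $\{k(W), k(W)+1\}$.  We have not decided which value
  occurs.  The smallest example is $I_2(3) \times I_2(5)$.
\end{Remark}

\end{document}
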